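\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\title{\bf Salem Numbers as Dynamical Degrees \\ of Rational Surface Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that almost every power of every Salem number is the dynamical degree
of a rational surface automorphism, over any field. This determines the entropy
values of rational surface automorphisms up to rational multiples. Over the
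complex numbers, a positive proportion of the Salem numbers of each degree occur
without passing to a power. The construction uses de Jonqui\`eres maps encoded
by binary words. It also realizes powers of every Pisot number by plane Cremona
maps, and so gives a converse, up to powers, to a theorem of Diller and Favre.
\end{abstract}

\section{Introduction} \label{sec:intro}

This paper is concerned with the numbers that occur as entropies of surface
automorphisms. By Gromov and Yomdin \cite{G,Y}, an automorphism $F$ of a complex
projective surface has topological entropy $h_{\mathrm{top}}(F)=\log \lambda(F)$,
where the {\sl dynamical degree} $\lambda(F)$ is the spectral radius of $F^*$ on
the second cohomology group. If $\lambda(F)>1$, then $\lambda(F)$ is a
{\sl Salem number}, that is, a real algebraic integer $\tau>1$ which is conjugate
to $\tau^{-1}$ and whose remaining conjugates, if any, lie on the unit circle.
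In this case the surface is birational to a torus, a K3 surface, an Enriques
surface or $\PP^2$ (see Cantat \cite{C}). For the first three classes the degree
of $\lambda(F)$ is at most $22$, and Brandhorst \cite{Br} determined which Salem
numbers have a power that occurs. Our aim is to solve the same problem for
rational surfaces, where the degree is unbounded.

Following constructions of Bedford and Kim \cite{BK1}, McMullen \cite{M} and
Diller \cite{D}, Uehara \cite{U} described the entropy values on rational
surfaces in terms of Weyl groups. Let $\ZZ^{1,N}$ be the lattice with orthogonal
basis $e_0,\dots,e_N$, where $(e_0,e_0)=1$ and $(e_i,e_i)=-1$ for $i \ge 1$.
For $N \ge 3$, the {\sl Weyl group} $W_N$ is generated by the reflections
$v \mapsto v+(v,\alpha_i)\alpha_i$ in
\[
\alpha_0=e_0-e_1-e_2-e_3, \qquad \alpha_i=e_i-e_{i+1} \quad (1 \le i \le N-1).
\]
Let $\Lambda$ be the set of spectral radii $\lambda(w)$ of the elements $w$ of
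all the groups $W_N$, and let $\EE$ be the set of entropies of automorphisms of
complex rational surfaces. Then \cite[Theorem 1.1]{U} states that
\begin{equation} \label{eqn:uehara}
\EE=\log \Lambda .
\end{equation}
This leaves open which numbers belong to $\Lambda$, and Brandhorst \cite{Br}
points out that the question appears hard for a given Salem number. It is known
that $\Lambda$ is well ordered and omits infinitely many Salem numbers
(Blanc and Cantat \cite{BC}) and that its order type is $\omega^{\omega}$
(Bot \cite{Bo}); Kim \cite{K} has given a recursive enumeration of it.
Our first result says that there is no restriction at all once powers are
allowed. Here {\sl almost all} $n$ means all $n$ in a set of positive integers
of natural density one.

\begin{theorem} \label{thm:main0}
Let $\tau$ be a Salem number. Then almost all $n$ have the following property:
for every field $k$, there are a smooth projective $k$-rational surface $X$ and
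an automorphism $F:X \to X$ defined over $k$ such that $\lambda(F)=\tau^n$.
In particular, $n \log \tau \in \EE$ for almost all $n$, and
\[
\QQ_{>0} \cdot \EE=\{0\} \cup \QQ_{>0} \cdot
\{\log \tau \mid \tau \text{ is a Salem number}\}.
\]
\end{theorem}

The proof does not depend on (\ref{eqn:uehara}). In combination with
(\ref{eqn:uehara}), the same method gives a sufficient condition which involves
no power and can be read off from the coefficients of a polynomial.

\begin{theorem} \label{thm:main1}
Let $m \ge 2$, and let
\begin{equation} \label{eqn:chi}
\chi(t)=t^m-a_1t^{m-1}-\cdots-a_{m-1}t+1 \qquad (a_j=a_{m-j} \in \ZZ)
\end{equation}
satisfy $\chi(1)<0$ and
\begin{equation} \label{eqn:condi}
\sum_{j=1}^{m-1}(a-a_j) \le a+2, \qquad \text{where } a:=\max_j a_j .
\end{equation}
Then $\chi$ has exactly one root $\lambda>1$, and $\log \lambda \in \EE$.
Moreover, for each even $d \ge 2$ there is $c(d)>0$ such that, for all large $x$,
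the proportion of the Salem numbers $\tau \le x$ of degree $d$ that satisfy
$\log \tau \in \EE$ is at least $c(d)$.
\end{theorem}

Next we turn to birational maps. A {\sl Pisot number} is a real algebraic integer
$\tau>1$ whose other conjugates lie in the open unit disk. Diller and Favre
\cite{DF} proved that the dynamical degree of a birational self-map of a
projective surface is $1$, a Salem number or a Pisot number (see \cite{BC} for
the statement over any field).

\begin{theorem} \label{thm:main2}
Let $\tau$ be a Pisot number with no negative conjugate, for instance the square
of any Pisot number. Then almost all $n$ have the following property: for every
field $k$, there is a birational self-map of $\PP^2$ defined over $k$ with
dynamical degree $\tau^n$.
\end{theorem}

Theorems \ref{thm:main0} and \ref{thm:main2}, together with the theorem of Diller
and Favre, determine the dynamical spectrum of the plane up to powers.

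\begin{corollary} \label{cor:stable}
Let $k$ be any field and $\lambda>1$ a real number. Some power of $\lambda$ is
the dynamical degree of a birational self-map of $\PP^2$ defined over $k$ if and
only if some power of $\lambda$ is a Salem number or a Pisot number.
\end{corollary}

Powers cannot be avoided in Theorem \ref{thm:main0}, and the least admissible
exponent cannot be bounded independently of $\tau$ (see Remark \ref{rem:sharp}).
We do not know whether ``almost all $n$'' can be replaced by ``all sufficiently
large $n$''.

We will prove these results by means of the notion of {\sl word data}. Consider
compositions of de Jonqui\`eres maps of $\PP^1 \times \PP^1$ which fix two curves
$C_+$ and $C_-$ pointwise, taken alternately along the two rulings. Each such map
transfers its base points from one of the curves to the other, so the history of
a point is a word in the letters $\pm$. The degree growth depends only on the
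autocorrelations of these words. For words of period $m$ it is governed by a
polynomial (\ref{eqn:chi}) whose coefficients are {\sl affine linear} in the
number of words of each kind, and these polynomials fill a cone of full
dimension. Suitable powers of any Salem number fall into this cone.

The closest earlier constructions are those of Bedford and Kim \cite{BK2}, whose
automorphisms realize polynomials (\ref{eqn:chi}) with all $a_j$ equal, and of
Bot \cite{Bo}, who varies the orbit lengths of a de Jonqui\`eres map. Maps of
de Jonqui\`eres type fixing a cubic pointwise were used by Blanc \cite{Bl} to
produce automorphisms. In positive characteristic, Harbourne \cite{H} realized
subgroups of finite index in $W_N$. Our degree count is in the spirit of
Halburd's method \cite{Ha}, and the cone (\ref{eqn:condi}) was suggested by the
interlacing constructions of Salem numbers of McKee and Smyth \cite{MS}.

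The plan of the article is the following. Section \ref{sec:pre} prepares the
de Jonqui\`eres maps. In Section \ref{sec:weyl} we attach a Weyl group element to
periodic word data and prove Theorem \ref{thm:main1}. Section \ref{sec:real}
realizes word data over the prime fields, and Section \ref{sec:proof} contains
the estimates that yield Theorems \ref{thm:main0} and \ref{thm:main2}.

\section{Preliminary} \label{sec:pre}

The dynamical degree of a birational self-map $F$ of a smooth projective surface
is $\lambda(F)=\lim_{n} (H \cdot (F^n)_*H)^{1/n}$, where $H$ is any ample class.
It is invariant under birational conjugacy and under extension of the ground
field, and $\lambda(F^n)=\lambda(F)^n$. For an automorphism it is the spectral
radius on the geometric N\'eron--Severi group (see \cite{BC}). It is thus enough
to work over prime fields, and {\sl from now on $k$ is $\QQ$ or $\mathbb{F}_p$}.
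Points and divisor classes are taken over an algebraic closure $\bar{k}$.
We begin with a standard fact.

\begin{lemma} \label{lem:lorentz}
An isometry $w$ of $\ZZ^{1,N}$ has at most one eigenvalue of modulus greater
than $1$, counted with multiplicity.
\end{lemma}
\begin{proof}
The generalized eigenspaces of these eigenvalues span the complexification of a
real subspace on which $w^{-n}$ tends to $0$. This subspace is totally isotropic,
so its dimension is at most $1$.
\end{proof}

Let $Y=\PP^1 \times \PP^1$, with affine coordinates $(x,y)$, and let $h_x$ and
$h_y$ be the classes of the curves $x=\mathrm{const}$ and $y=\mathrm{const}$.
We use the two curves
\[
C_+=\{x=y\}, \qquad C_-=\{x+y=1\}.
\]
An element $a \in \bar{k}$ is called {\sl admissible} if $a \ne 1-a$. Then the
fibre $y=a$ meets $C_+$ and $C_-$ in the distinct points
\[
a^+:=(a,a), \qquad a^-:=(1-a,a).
\]
The involution $\iota(x,y)=(y,x)$ preserves $C_+$ and $C_-$, and
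\begin{equation} \label{eqn:swap}
\iota(a^+)=a^+, \qquad \iota(a^-)=(1-a)^- .
\end{equation}
For a monic polynomial $f \in k[y]$ with admissible roots, put
$f^{\vee}(y):=(-1)^{\deg f}f(1-y)$ and
\[
\nu(f):=
\begin{cases}
f(1/2) & (\mathrm{char}\,k \ne 2) \\
\text{the coefficient of } y^{\deg f-1} \text{ in } f & (\mathrm{char}\,k=2).
\end{cases}
\]
Thus $\nu$ takes values in a group $G_k$, which is $k^{\times}$ in the first case
and the additive group of $k$ in the second, and it turns products of polynomials
into the group law. For $P$ and $Q$ of the same degree $r$, the equality
$\nu(P)=\nu(Q)$ means that
\begin{equation} \label{eqn:T}
P-Q=(2y-1)\,T \quad \text{for some } T \in k[y] \text{ with } \deg T \le r-2 .
\end{equation}

\begin{definition} \label{def:pair}
An {\sl admissible pair of degree $r$} is a pair $(P,Q)$ of monic polynomials of
degree $r$ in $k[y]$ such that $PQ$ has $2r$ distinct admissible roots and
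$\nu(P)=\nu(Q)$. It defines a birational map $J_{P,Q}:(x,y) \mapsto (z,y)$ of
$Y$ by
\[
\frac{z-y}{z+y-1}=\frac{P(y)}{Q(y)} \cdot \frac{x-y}{x+y-1}.
\]
\end{definition}

\begin{lemma} \label{lem:jonq}
For an admissible pair $(P,Q)$ of degree $r$, put
\[
I=\{a^+ \mid Q(a)=0\} \cup \{a^- \mid P(a)=0\}, \quad
I'=\{a^- \mid Q(a)=0\} \cup \{a^+ \mid P(a)=0\}.
\]
Then $J_{P,Q}$ lifts to an isomorphism $\widetilde{J}$ from the blowup of $I$ to
the blowup of $I'$, which preserves $y$ and maps the strict transform of
$C_{\pm}$ to that of $C_{\pm}$. If $E_a$ and $E_a'$ are the exceptional classes
over the points of $I$ and $I'$ on the fibre $y=a$, then
\[
\widetilde{J}^*h_y=h_y, \qquad \widetilde{J}^*E_a'=h_y-E_a, \qquad
\widetilde{J}^*h_x=h_x+r\,h_y-\sum_a E_a .
\]
\end{lemma}
\begin{proof}
With $T$ as in (\ref{eqn:T}), the matrix
\[
\begin{pmatrix} Q+(y-1)T & -y(y-1)T \\ -T & Q+yT \end{pmatrix}
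\]
has eigenvectors $(y,1)$ and $(1-y,1)$, with eigenvalues $Q$ and $P$. Hence it
gives the action of $J_{P,Q}$ on $x$. Its entries have degree at most $r$ and its
determinant $PQ$ has degree $2r$. So $J_{P,Q}$ is an isomorphism away from the
fibres over the roots of $PQ$, and in particular near the fibre $y=\infty$.

Near the fibre over a root $a$ we may use the fibre coordinate
$\xi=(x-y)/(x+y-1)$. Then $C_+=\{\xi=0\}$, $C_-=\{\xi=\infty\}$, and the map is
$\xi \mapsto \xi P/Q$. As $a$ is a simple root, this is the elementary
transformation that blows up the point of $I$ on the fibre and contracts the
fibre to the point of $I'$. This proves everything but the last formula. The
class $\widetilde{J}^*h_x$ has intersection number $1$ with $h_y$ and $0$ with
each $h_y-E_a$, and its square is $0$, which gives the last formula.
\end{proof}

The base points will be supplied by the following lemma.

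\begin{lemma} \label{lem:poly}
For each $M \ge 1$ there is an integer $\kappa_*(M) \ge 2$, independent of $k$,
with the following property. For every $\kappa \ge \kappa_*(M)$ and every
$\gamma \in G_k$, there are at least $2M$ monic irreducible polynomials
$f \in k[y]$ of degree $\kappa$ with $f^{\vee} \ne f$ and $\nu(f)=\gamma$.
\end{lemma}
\begin{proof}
The roots of an irreducible polynomial of degree at least $2$ are admissible.
For $k=\QQ$, take $f=(y-\frac12)^{\kappa}+c\,(y-\frac12)^{\kappa-1}+\gamma$ with
$c \in \QQ^{\times}$. Then $f^{\vee} \ne f$, and $f$ is irreducible for
infinitely many $c$ by Hilbert's irreducibility theorem.

Let $k=\mathbb{F}_p$. The characteristic polynomial of
$a \in \mathbb{F}_{p^{\kappa}}$ has $\nu$ equal to the norm of $\frac12-a$ if $p$
is odd, and to the trace of $a$ if $p=2$. So $\nu=\gamma$ for at least
$p^{\kappa-1}$ elements $a$. At most $2p^{\kappa/2}$ elements lie in a proper
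subfield. If $a$ has degree $\kappa$ and is conjugate to $1-a$, then
$a^{p^i}=1-a$ for some $0<i<\kappa$; applying this twice gives $i=\kappa/2$, so
there are at most $p^{\kappa/2}$ such elements. For $\kappa \ge 6$ we thus obtain
at least
$(p^{\kappa-1}-3p^{\kappa/2})/\kappa \ge 2^{\kappa/2}(2^{\kappa/2-1}-3)/\kappa$
polynomials, and this tends to infinity with $\kappa$.
\end{proof}

\begin{remark} \label{rem:poly}
By Lemma \ref{lem:poly}, one can choose successively $M$ irreducible polynomials
$f$, of any prescribed degrees at least $\kappa_*(M)$ and with any prescribed
values of $\nu$, so that the $2M$ polynomials $f$, $f^{\vee}$ are distinct.
The sets $\{a,1-a\}$, where $a$ runs over the roots of all the $f$, are then
pairwise disjoint.
\end{remark}

\section{Construction of Weyl Group Elements} \label{sec:weyl}

In this section we introduce word data and compute the growth rate attached to
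them. A {\sl word} is a map $\eps:\ZZ \to \{+1,-1\}$. We say that it
{\sl jumps at $n$} if $\eps(n) \ne \eps(n+1)$.

\begin{definition} \label{def:data}
{\sl Word data} consist of a family $(\eps_{\omega})_{\omega \in \Omega}$ of
words and a permutation $\sigma$ of $\Omega$ such that
\begin{itemize}
\item $\eps_{\sigma(\omega)}(n)=\eps_{\omega}(n+1)$ for all $\omega$ and $n$, and
\item the sets $\Omega_n:=\{\omega \mid \eps_{\omega} \text{ jumps at } n\}$ are finite.
\end{itemize}
\end{definition}

Put $u_{\omega}(n):=(\eps_{\omega}(n+1)-\eps_{\omega}(n))/2$. The numbers
\[
c_j:=\sum_{\omega \in \Omega} u_{\omega}(n)\,u_{\omega}(n-j) \qquad (j \ge 0)
\]
do not depend on $n$, and $c_0=\#\Omega_n$. We define the power series
\[
\Delta(z):=1-z^2-\frac{c_0}{2}\,z-\sum_{j \ge 1}c_j z^{j+1}.
\]

\begin{lemma} \label{lem:rec}
Let $d_0=0$, $d_1=1$, $\mu_{\omega}(1)=0$, and for $n \ge 1$ let
\begin{equation} \label{eqn:rec}
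\begin{aligned}
d_{n+1}&=d_{n-1}+\frac{c_0}{2}\,d_n-\sum_{\omega \in \Omega_n}\mu_{\omega}(n), \\
\mu_{\omega}(n+1)&=
\begin{cases}
d_n-\mu_{\omega}(n) & (\omega \in \Omega_n) \\
\mu_{\omega}(n) & (\omega \notin \Omega_n).
\end{cases}
\end{aligned}
\end{equation}
Then $\sum_{n \ge 0}d_nz^n=z/\Delta(z)$.
\end{lemma}
\begin{proof}
In both cases of (\ref{eqn:rec}) one has
$\eps_{\omega}(n+1)\mu_{\omega}(n+1)=\eps_{\omega}(n)\mu_{\omega}(n)+u_{\omega}(n)d_n$.
Hence $\eps_{\omega}(n)\mu_{\omega}(n)=\sum_{i=1}^{n-1}u_{\omega}(i)d_i$.
Since $u_{\omega}(n)$ equals $-\eps_{\omega}(n)$ for $\omega \in \Omega_n$ and
vanishes otherwise, it follows that
\[
d_{n+1}=d_{n-1}+\frac{c_0}{2}\,d_n+\sum_{j=1}^{n-1}c_j\,d_{n-j} \qquad (n \ge 1),
\]
which is the assertion.
\end{proof}

Now we consider periodic words. For a subset $A \subset \ZZ/l\ZZ$, let
$\eps_A(n)$ be $-1$ if $n \bmod l$ lies in $A$, and $+1$ otherwise.
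The {\sl cycle} of $A$, of {\sl length} $l$, is the word data formed by the $l$
words $\eps_A(\,\cdot+s)$ with $s \in \ZZ/l\ZZ$, and $\sigma(s)=s+1$.
Let $\Omega$ be a disjoint union of finitely many cycles whose lengths divide $m$.
We put
\[
\rho(j):=\sum_A \#\bigl(A \setminus (A+j)\bigr), \qquad
\chi_{\Omega}(t):=t^m-\sum_{j=1}^{m-1}\bigl(\rho(j)-2\bigr)t^{m-j}+1,
\]
where the first sum runs over the cycles in $\Omega$. The function $\rho$ is even
and $m$-periodic, with $\rho(0)=0$. In particular $\chi_{\Omega}$ is reciprocal.

\begin{lemma} \label{lem:cycle}
For a union of cycles as above, $c_0=2\rho(1)$ and
\[
\Delta(z)=\frac{(1-z)^2\,\chi_{\Omega}(z)}{1-z^m}.
\]
\end{lemma}
\begin{proof}
The cycle of $A$ contributes to $c_j$ the sum over $s \in \ZZ/l\ZZ$ of
\[
\bigl(1_A(s)-1_A(s+1)\bigr)\bigl(1_A(s-j)-1_A(s-j+1)\bigr).
\]
As $\#(A \cap (A+j))=\#A-\#(A \setminus (A+j))$, we get
$c_j=\rho(j+1)-2\rho(j)+\rho(j-1)$ for $j \ge 0$. Therefore
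\[
\Delta(z)=(1-z)^2\Bigl(\frac{1+z}{1-z}-\sum_{j \ge 1}\rho(j)z^j\Bigr).
\]
Multiplying the last bracket by $1-z^m$ gives
$1+\sum_{j=1}^{m-1}(2-\rho(j))z^j+z^m=\chi_{\Omega}(z)$.
\end{proof}

Assume that $\chi_{\Omega}(1)<0$. Then $\rho \ne 0$, so that
$N:=\#\Omega+1 \ge 3$. Number the elements of $\Omega$ from $1$ to $N-1$, and take
the basis
\[
h_0=e_0-e_1, \quad h_1=e_0-e_2, \quad E_1=e_0-e_1-e_2, \quad
E_{\omega}=e_{\omega+1} \quad (\omega \ge 2)
\]
of $\ZZ^{1,N}$. Its only nonzero products are $(h_0,h_1)=1$ and
$(E_{\omega},E_{\omega})=-1$, as on a blowup of $Y$. Starting from
$E_{\omega}(1):=E_{\omega}$, define vectors for $n \ge 1$ by
\begin{equation} \label{eqn:vec}
\begin{aligned}
h_{n+1}&=h_{n-1}+\frac{c_0}{2}\,h_n-\sum_{\omega \in \Omega_n}E_{\omega}(n), \\
E_{\omega}(n+1)&=
\begin{cases}
h_n-E_{\omega}(n) & (\omega \in \Omega_n) \\
E_{\omega}(n) & (\omega \notin \Omega_n).
\end{cases}
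\end{aligned}
\end{equation}
Let $w_{\Omega}$ be the linear map with $h_0 \mapsto h_1$, $h_1 \mapsto h_2$ and
$E_{\sigma(\omega)} \mapsto E_{\omega}(2)$. Since $\sigma(\omega) \in \Omega_n$ if
and only if $\omega \in \Omega_{n+1}$, induction on $n$ gives
\begin{equation} \label{eqn:shift}
w_{\Omega}(h_n)=h_{n+1}, \qquad
w_{\Omega}\bigl(E_{\sigma(\omega)}(n)\bigr)=E_{\omega}(n+1).
\end{equation}

\begin{proposition} \label{pro:weyl}
Let $\Omega$ be a finite union of cycles whose lengths divide $m$, with
$\chi_{\Omega}(1)<0$. Then $w_{\Omega} \in W_N$. Moreover, $\chi_{\Omega}$ has
exactly one root of modulus greater than $1$, counted with multiplicity, and this
root is $\lambda(w_{\Omega})$.
\end{proposition}
\begin{proof}
In the new basis we have
\[
\alpha_0=E_1-E_2, \quad \alpha_1=h_1-h_0, \quad \alpha_2=h_0-E_1-E_2, \quad
\alpha_i=E_{i-1}-E_i \quad (i \ge 3).
\]
Thus $W_N$ contains the exchange of $h_0$ and $h_1$, all permutations of the
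$E_{\omega}$, and the reflections in $h_1-E_{\omega}-E_{\omega'}$ for
$\omega \ne \omega'$. Such a reflection, composed with the transposition of
$E_{\omega}$ and $E_{\omega'}$, acts by
\[
h_0 \mapsto h_0+h_1-E_{\omega}-E_{\omega'}, \qquad
E_{\omega} \mapsto h_1-E_{\omega}, \qquad E_{\omega'} \mapsto h_1-E_{\omega'},
\]
and fixes the other basis vectors. As $\#\Omega_1=c_0$ is even, we can divide
$\Omega_1$ into pairs. The product of the corresponding maps fixes $h_1$ and sends
$h_0$ to $h_2$ and $E_{\omega}$ to $E_{\omega}(2)$. It differs from $w_{\Omega}$ by
the exchange of $h_0$ and $h_1$ and a permutation. Hence $w_{\Omega} \in W_N$.

The numbers $d_n=(h_0,h_n)$ and $\mu_{\omega}(n)=(h_0,E_{\omega}(n))$ satisfy the
assumptions of Lemma \ref{lem:rec}. By (\ref{eqn:shift}) and Lemma \ref{lem:cycle},
\[
\bigl(h_0,(1-zw_{\Omega})^{-1}h_0\bigr)=\frac{z(1-z^m)}{(1-z)^2\,\chi_{\Omega}(z)}.
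\]
Since $\chi_{\Omega}$ is reciprocal, each of its roots of modulus greater than $1$
is therefore an eigenvalue of $w_{\Omega}$ of at least the same multiplicity.
There is such a root because $\chi_{\Omega}(1)<0$, and Lemma \ref{lem:lorentz}
completes the proof.
\end{proof}

\begin{example} \label{ex:lehmer}
The single cycle of $\{0,1,2\} \subset \ZZ/10\ZZ$ has
$(\rho(1),\dots,\rho(9))=(1,2,3,3,3,3,3,2,1)$. Thus
$\chi_{\Omega}=t^{10}+t^9-t^7-t^6-t^5-t^4-t^3+t+1$ is Lehmer's polynomial.
\end{example}

The next lemma shows that very simple cycles already produce every polynomial in
a cone of full dimension.

\begin{lemma} \label{lem:cone}
Let $\chi$ be as in (\ref{eqn:chi}), and let $B$ be an integer such that
\[
\kappa_j:=B-a_j \quad (1 \le j \le m-1), \qquad
\kappa_0:=B+2-\sum_{j=1}^{m-1}\kappa_j
\]
are nonnegative. Let $\Omega$ be the union of
\begin{itemize}
\item $\kappa_0$ copies of the cycle of $(\ZZ/m\ZZ) \setminus \{0\}$,
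\item $\kappa_i$ copies of the cycle of $\{0,i\} \subset \ZZ/m\ZZ$, for $1 \le i<m/2$,
\item $\kappa_{m/2}$ copies of the cycle of $\{0\} \subset \ZZ/(m/2)\ZZ$, if $m$ is even.
\end{itemize}
Then $\chi_{\Omega}=\chi$.
\end{lemma}
\begin{proof}
Let $1 \le j \le m-1$. A cycle of the first kind contributes $1$ to $\rho(j)$.
The cycle of $\{0,i\}$ contributes $1$ if $j \equiv \pm i \pmod m$, and $2$
otherwise. A cycle of the third kind contributes $0$ if $j=m/2$, and $1$ otherwise.
Since $\kappa_i=\kappa_{m-i}$, we obtain
$\rho(j)=\kappa_0+\sum_{i=1}^{m-1}\kappa_i-\kappa_j=a_j+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Condition (\ref{eqn:condi}) allows us to take $B=a$ in Lemma \ref{lem:cone}.
Proposition \ref{pro:weyl} then shows that $\chi$ has exactly one root $\lambda$
of modulus greater than $1$, and that $\lambda \in \Lambda$. Hence
$\log \lambda \in \EE$ by (\ref{eqn:uehara}).

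For the second assertion let $m=d$, and let $a_1,\dots,a_{d/2}$ be any integers in
$[(1-\frac{1}{2d})(x-1),\,x-1]$. For large $x$, these polynomials satisfy
$\chi(1)<0$ and (\ref{eqn:condi}), their number is at least a positive constant
times $x^{d/2}$, and $\lambda \le 1+a \le x$. The roots of $\chi$ other than
$\lambda^{\pm 1}$ lie on the unit circle, and $\lambda$ is conjugate to
$\lambda^{-1}$, since the norm of $\lambda^{-1}$ is a nonzero integer. So if $\chi$
is reducible, Kronecker's theorem shows that it vanishes at one of the finitely
many roots of unity $\zeta$ of degree at most $d$. The equation $\chi(\zeta)=0$
determines $a_{d/2}$ from the other coefficients. Thus only $O(x^{d/2-1})$ of our
polynomials are reducible, and the others give distinct Salem numbers of degree
$d$. On the other hand, the minimal polynomial of a Salem number $\tau \le x$ of
degree $d$ is determined by $d/2$ coefficients of modulus at most $2^dx$. So there
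are $O(x^{d/2})$ such numbers in all, and the assertion follows.
\end{proof}

\section{Realizability} \label{sec:real}

The purpose of this section is to realize word data by maps over the prime field
$k$. We treat periodic words first, which give automorphisms, and then words with
finitely many jumps, which give Pisot numbers.

A {\sl trajectory} of a word $\eps_{\omega}$ is a sequence of admissible elements
$a_{\omega}(n) \in \bar{k}$, $n \in \ZZ$, such that
\begin{equation} \label{eqn:traj}
a_{\omega}(n+1)=
\begin{cases}
a_{\omega}(n) & (\eps_{\omega}(n+1)=+1) \\
1-a_{\omega}(n) & (\eps_{\omega}(n+1)=-1).
\end{cases}
\end{equation}
It is determined by its {\sl value} $a_{\omega}(n)$ at any one time $n$.
The {\sl position} of $\omega$ at time $n$ is the point $a_{\omega}(n)^{\pm}$, with
the sign of $\eps_{\omega}(n)$. Given trajectories for all words of some word data,
put
\begin{equation} \label{eqn:PQ}
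P_n:=\prod_{\substack{\omega \in \Omega_n \\ \eps_{\omega}(n)=-1}}\bigl(y-a_{\omega}(n)\bigr),
\qquad
Q_n:=\prod_{\substack{\omega \in \Omega_n \\ \eps_{\omega}(n)=+1}}\bigl(y-a_{\omega}(n)\bigr).
\end{equation}
If $(P_n,Q_n)$ is an admissible pair, its degree is $c_0/2$, and we put
\[
g_n:=\iota \circ J_{P_n,Q_n}.
\]
By Lemma \ref{lem:jonq} and (\ref{eqn:swap}), the map $g_n$ blows up the positions
at time $n$ of the words in $\Omega_n$, and contracts the fibres through them to
the positions of the same words at time $n+1$.

\begin{proposition} \label{pro:auto}
Let $A_1,\dots,A_r$ be subsets of $\ZZ/m\ZZ$ of even cardinality, with
$A_1=(\ZZ/m\ZZ) \setminus \{0\}$. Let $\Omega$ be the union of
$\kappa_i \ge \kappa_*(rm)$ copies of the cycle of $A_i$, for $1 \le i \le r$, and
assume that $\chi_{\Omega}(1)<0$. Then there are a blowup $X$ of $Y$ at $\#\Omega$
distinct points and an automorphism $F:X \to X$, both defined over $k$, such that
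$F^*=w_{\Omega}^m$. In particular, $\lambda(F)=\lambda(w_{\Omega})^m$.
\end{proposition}
\begin{proof}
As $\#A_i$ is even, (\ref{eqn:traj}) shows that every trajectory has period $m$.
For $1 \le i \le r$ and $s \in \ZZ/m\ZZ$, call the $\kappa_i$ copies of the word
$\eps_{A_i}(\,\cdot+s)$ the {\sl block} $(i,s)$. We choose an irreducible
polynomial $f_{i,s}$ of degree $\kappa_i$ as in Remark \ref{rem:poly}, and take
its roots as the values of the words of this block at the times $n \equiv -s$.
At any time, the values of the block are then the roots of $f_{i,s}$ or of
$f_{i,s}^{\vee}$. Hence different words always lie on different fibres of $y$, and
$P_n,Q_n \in k[y]$ have period $m$ in $n$.

It remains to prescribe the $\nu(f_{i,s})$ so that $(P_n,Q_n)$ is admissible.
Let $H_n$ be the product of $y-a_{\omega}(n)$ over all $\omega$ with
$\eps_{\omega}(n)=+1$. By (\ref{eqn:traj}) we have
\[
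H_{n+1}\,Q_n=H_n\,P_n .
\]
The degree of $H_n$ is $\sum_i \kappa_i(m-\#A_i)$ for all $n$, so
$\deg P_n=\deg Q_n$. Among the blocks $(1,s)$, only the one with $s \equiv -n$
contributes to $H_n$, and it contributes $f_{1,-n}$. We choose the polynomials with
$i \ge 2$ first, and then choose each $f_{1,-n}$ so that $\nu(H_n)$ is the identity
element of $G_k$. Then $\nu(P_n)=\nu(Q_n)$ for all $n$.

Let $X_n$ be the blowup of $Y$ at the positions of all words at time $n$. These
points form a Galois invariant set, so $X_n$ is defined over the perfect field $k$,
and $X_{n+m}=X_n$. If $\omega \notin \Omega_n$, then $J_{P_n,Q_n}$ is a local
isomorphism at the position of $\omega$ and fixes it, so $g_n$ sends it to the
position of $\omega$ at time $n+1$. Together with Lemma \ref{lem:jonq}, this shows
that $g_n$ lifts to an isomorphism $X_n \to X_{n+1}$. Thus
$F:=g_m \circ \cdots \circ g_1$ is an automorphism of $X:=X_1$.

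Identify the classes $h_x$, $h_y$ and the exceptional classes on $X$ with $h_0$,
$h_1$ and the $E_{\omega}$. Comparing Lemma \ref{lem:jonq} with (\ref{eqn:vec}), we
see by induction that the corresponding classes on $X_n$ pull back under
$g_{n-1} \circ \cdots \circ g_1$ to $h_{n-1}$, $h_n$ and $E_{\omega}(n)$. Taking
$n=m+1$, and using (\ref{eqn:shift}) and $\sigma^m=\mathrm{id}$, we obtain
$F^*=w_{\Omega}^m$.
\end{proof}

For words with finitely many jumps the set $\Omega$ is infinite. Over a finite
field different words are then forced to share positions, so that infinitely near
points have to be taken into account.

\begin{proposition} \label{pro:pisot}
For any $d \ge 2$ and $m \ge d+2$ there is a constant $K$, independent of $k$, with
the following property. Let $\lambda$ be a Pisot number with minimal polynomial
$t^d+b_1t^{d-1}+\cdots+b_d$, and assume that
\begin{equation} \label{eqn:pisot}
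-b_1 \ge K\,b_2, \qquad b_2 \ge K\,(1+R), \qquad \text{where } R:=|b_3|+\cdots+|b_d|.
\end{equation}
Then there is a birational self-map $F$ of $Y$ over $k$ with $\lambda(F)=\lambda^m$.
\end{proposition}
\begin{proof}
Let $\ell \in \{d,d+1\}$ be odd, so that $3 \le \ell<m$. Put
$\kappa_*:=\kappa_*((\ell+3)m)$ and $K:=(\ell+1)(\kappa_*+2)$. We agree that $b_j=0$
for $j>d$. The proof has three steps.

\medskip\noindent
\underline{Step 1}: the word data. We use the following $\ell+3$ types of words.
\[
\begin{array}{c|c|c}
\text{type} & \text{letter before the first jump} & \text{jumps at} \\ \hline
V_- & -1 & 0 \\
V_+ & +1 & 0 \\
V_0 & +1 & 0,\ 1 \\
V_j \quad (1 \le j \le \ell-1) & +1 & 0,\ 1,\ j+1 \\
V_{\ell} & +1 & 0,\ \ell
\end{array}
\]
Let $\Omega$ consist of $t_-,t_+,t_0,\dots,t_{\ell}$ copies, respectively, of all
the translates of these words, where
\[
t_j:=\kappa_*+R-\sum_{i \ge j+2}b_i \quad (1 \le j \le \ell), \qquad
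T:=t_1+\cdots+t_{\ell-1},
\]
\[
t_0:=1+b_2-t_1-T, \qquad t_+:=-b_1-2T-t_0-t_{\ell}, \qquad t_-:=-b_1-T-t_0-t_{\ell}.
\]
All these numbers are at least $\kappa_*$. Indeed,
$\kappa_* \le t_j \le \kappa_*+2R$ for $1 \le j \le \ell$, and
$b_2 \ge (\ell+1)(\kappa_*+2R)$ by (\ref{eqn:pisot}). This gives $t_0 \ge \kappa_*$
and $2T+t_0+t_{\ell} \le 2b_2$, whence $t_{\pm} \ge (K-2)b_2 \ge \kappa_*$.

At each time there are $t_++t_0+2T+t_{\ell}=-b_1$ jumps from $+1$ to $-1$, and
$t_-+t_0+T+t_{\ell}=-b_1$ jumps from $-1$ to $+1$. Two consecutive jumps of a word
at distance $j$ contribute $-1$ to $c_j$, and the first and third jumps of $V_j$
contribute $+1$ to $c_{j+1}$. Hence
\[
c_0=-2b_1, \quad c_1=-t_0-T-t_1=-1-b_2, \quad
c_j=t_{j-1}-t_j=-b_{j+1} \quad (2 \le j \le \ell),
\]
and $c_j=0$ for $j>\ell$. That is,
\begin{equation} \label{eqn:Dpisot}
\Delta(z)=1+b_1z+\cdots+b_dz^d .
\end{equation}

\medskip\noindent
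\underline{Step 2}: the maps. For each type $V$ and each $s \in \ZZ/m\ZZ$, choose an
irreducible polynomial $f_{V,s}$ as in Remark \ref{rem:poly}, whose degree is the
number of copies of $V$. For each $n \equiv s$, take its roots as the values at time
$n$ of the words of type $V$ that jump for the first time at $n$. The polynomials
$P_n,Q_n \in k[y]$ of (\ref{eqn:PQ}) then have period $m$ and degree $-b_1$. Since
$\ell<m$, each $f_{V,s}$ contributes at most one factor, $f_{V,s}$ or
$f_{V,s}^{\vee}$, to $P_nQ_n$, so the roots of $P_nQ_n$ are distinct. The polynomial
$f_{V_-,s}$ contributes only to the $P_n$ with $n \equiv s$. Choosing these
polynomials last, we can arrange that $\nu(P_n)=\nu(Q_n)$ for all $n$. Thus the
maps $g_n$ are defined, and we put $F:=g_m \circ \cdots \circ g_1$.

\medskip\noindent
\underline{Step 3}: the degrees. Extend the ground field by a transcendental element
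$c$. Put $\Gamma_1:=\{x=c\}$, and let $\Gamma_{n+1}$ be the strict transform of
$\Gamma_n$ under $g_n$. None of these curves is defined over $\bar{k}$, so none is
contracted and none equals $C_{\pm}$. Put $d_n:=\Gamma_n \cdot h_y$ and $d_0:=0$.
Then $d_1=1$ and $\Gamma_n \cdot h_x=d_{n-1}$.

To each point $a^{\pm}$ with $a \in \bar{k}$ admissible, attach the {\sl list} of
multiplicities of $\Gamma_n$ at $a^{\pm}$ and at the successive points infinitely
near to it on $C_{\pm}$. For $n=1$ all lists are zero. By Lemma \ref{lem:jonq}, the
map $J_{P_n,Q_n}$ changes the lists only as follows. Each $\omega \in \Omega_n$
removes the first entry $\mu$ from the list at its position $a^{\pm}$, and inserts
$d_n-\mu$ at the head of the list at $a^{\mp}$. Indeed, on the common blowup, the
exceptional curve over the new point $a^{\mp}$ is the strict transform of the
fibre, which meets that of $\Gamma_n$ with multiplicity $d_n-\mu$, and the strict
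transforms of $C_+$ and $C_-$ are preserved. Afterwards $\iota$ permutes the lists
according to (\ref{eqn:swap}). The last formula of Lemma \ref{lem:jonq} shows that
$d_{n+1}$ is $d_{n-1}+\frac{c_0}{2}d_n$ minus the sum of the removed entries.

We claim that the entry removed by $\omega \in \Omega_n$ is $0$ if $\omega$ has no
jump in $[1,n-1]$, and is otherwise the entry inserted by $\omega$ at its preceding
jump. Fix a root $a$ of some $f_{V,s}$. The four lists at $a^{\pm}$ and
$(1-a)^{\pm}$ are touched only by one word for each $n_0 \equiv s$, namely the word
whose first jump is at $n_0$ and has value $a$. Its jumps lie in $[n_0,n_0+\ell]$,
and these intervals are disjoint. Between two consecutive jumps of $\omega$, the
inserted entry therefore stays at the head of its list, which moves with the
position of $\omega$ by (\ref{eqn:swap}) and (\ref{eqn:traj}). This proves the
second case of the claim. In the first case, if $n_0 \le 0$, then none of the four
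lists has yet been touched. Otherwise $n=n_0$ is the first jump of $\omega$.
If $V=V_-$, the entry is removed from a list on $C_-$, and nothing is ever inserted
at $a^-$ or $(1-a)^-$. For the other types it is removed from the list at $a^+$.
A word of these types returns to $C_+$, if at all, after $1$ or $\ell$ steps. Both
numbers are odd, so it returns at $(1-a)^+$, and nothing is ever inserted at $a^+$.
In either case the list is still zero, and the claim is proved.

The claim says that the removed entries are the numbers $\mu_{\omega}(n)$ of
(\ref{eqn:rec}). By Lemma \ref{lem:rec} and (\ref{eqn:Dpisot}),
\[
\sum_{n \ge 0}d_nz^n=\frac{z}{1+b_1z+\cdots+b_dz^d}.
\]
The only pole of least modulus is the simple pole $\lambda^{-1}$, so
$d_n/\lambda^n$ tends to a nonzero limit. The map $g_1$ sends $\{y=c\}$ to
$\{x=c\}$, and the same argument applies when started at time $2$. For $H=h_x+h_y$
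we therefore have
\[
H \cdot (F^n)_*H=d_{mn+1}+2d_{mn}+d_{mn-1} \qquad (n \ge 1),
\]
and hence $\lambda(F)=\lambda^m$.
\end{proof}

\section{Proof of the Main Theorems with Estimates} \label{sec:proof}

It remains to find enough powers of a given number to which Propositions
\ref{pro:auto} and \ref{pro:pisot} apply. We use Vinogradov's theorem \cite{V} in
the following form: {\sl if $\zeta \in \mathbb{C}$ has modulus $1$ and is not a root
of unity, then the average of $\zeta^q$ over the primes $q \le x$ tends to $0$ as
$x \to \infty$}. Call a set of primes {\sl large} if the sum of the reciprocals of
its elements diverges. This is the case for any set of positive lower density in the
primes.

\begin{lemma} \label{lem:sieve}
Let $\mathcal{N}$ be a set of positive integers which contains all multiples of its
elements. Assume that, for each $m$ in a large set of primes, the set of primes $q$
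with $mq \in \mathcal{N}$ is large. Then $\mathcal{N}$ has density one.
\end{lemma}
\begin{proof}
The integers divisible by no prime of a finite set $\mathcal{P}$ have density
$\prod_{q \in \mathcal{P}}(1-1/q)$. Hence almost all integers have a prime factor in
any given large set. It follows that, for each $m$ as in the statement,
$\mathcal{N}$ contains all multiples of $m$ outside a set of density zero. So the
complement of $\mathcal{N}$ has upper density at most $\prod(1-1/m)$, the product
being taken over any finite set of such $m$. This product can be made arbitrarily
small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main0}]
Let $\mathcal{N}$ be the set of all $n$ with the stated property. It contains all
multiples of its elements, since we can iterate. Let $d=2g+2$ be the degree of
$\tau$, and let $\beta_j^{\pm 1}=e^{\pm 2\pi i\theta_j}$, $1 \le j \le g$, be its
conjugates on the unit circle. As observed by Salem \cite{S}, no product
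$\prod \beta_j^{n_j}$ with $(n_j) \ne 0$ is a root of unity. Indeed, if $n_1 \ne 0$,
say, an automorphism of $\bar{\QQ}$ taking $\beta_1$ to $\tau$ keeps the other
$\beta_j$ on the unit circle, and takes the product to a number of modulus
$\tau^{n_1} \ne 1$. By Vinogradov's theorem and Weyl's criterion, the points
$q\theta=(q\theta_1,\dots,q\theta_g)$, with $q$ prime, are equidistributed in
$(\mathbb{R}/\ZZ)^g$.

Fix an odd prime $m$ with $d-1$ dividing $m-1$. These primes form a large set by
Dirichlet's theorem. For a prime $q$, consider
\[
\chi_q(t):=\frac{t^{m-1}-1}{t^{d-1}-1} \cdot (t-\tau^q)(t-\tau^{-q})
\prod_{j=1}^{g}\bigl(t^2-2\cos(2\pi q\theta_j)\,t+1\bigr).
\]
This is a monic reciprocal polynomial of degree $m$ with integer coefficients, so
it has the form (\ref{eqn:chi}). The coefficients of $\tau^{-q}\chi_q$ are
continuous functions of $\tau^{-q}$ and $q\theta$. When $\tau^{-q}$ tends to $0$ and
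$q\theta$ tends to the point $(j/(d-1))_{j=1}^g$, the polynomial $\tau^{-q}\chi_q$
tends to
\[
\frac{t^{m-1}-1}{t^{d-1}-1} \cdot (-t) \cdot \frac{t^{d-1}-1}{t-1}
=-(t+t^2+\cdots+t^{m-1}).
\]
Put $\eta:=1/(6m)$. By equidistribution, there is a large set of primes $q$ for
which the coefficients of $\chi_q$ satisfy
\[
(1-\eta)\tau^q \le a_j \le (1+\eta)\tau^q \qquad (1 \le j \le m-1).
\]
For such $q$, take $B:=\lceil (1+2\eta)\tau^q \rceil$ in Lemma \ref{lem:cone}. Then
\[
\eta\tau^q \le \kappa_j \le 3\eta\tau^q+1 \quad (1 \le j \le m-1), \qquad
\kappa_0 \ge \tau^q-(m-1)(3\eta\tau^q+1) \ge \frac{\tau^q}{2}-m .
\]
With finitely many exceptions $q$, we thus have $\chi_q(1)<0$, and
$\kappa_0,\dots,\kappa_{m-1}$ are at least $\kappa_*(m(m+1)/2)$. As $m$ is odd, the
word data $\Omega$ of Lemma \ref{lem:cone} are built from $(m+1)/2$ subsets of
$\ZZ/m\ZZ$, all of even cardinality. Proposition \ref{pro:weyl} gives
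$\lambda(w_{\Omega})=\tau^q$, and Proposition \ref{pro:auto} gives an automorphism
with dynamical degree $\tau^{mq}$ on a blowup of $Y$ over each prime field.
Hence $mq \in \mathcal{N}$, and Lemma \ref{lem:sieve} shows that $\mathcal{N}$ has
density one.

The assertions on $\EE$ follow by extending scalars to $\mathbb{C}$, because every
nonzero element of $\EE$ is the logarithm of a Salem number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\tau$ be any Pisot number, of degree $d$. If two distinct conjugates had the
same $n$-th power, then an automorphism of $\bar{\QQ}$ taking the first to $\tau$
would give a conjugate other than $\tau$ of modulus $\tau$. So the ratio of two
distinct conjugates is never a root of unity. In particular, each $\tau^n$ is a
Pisot number of degree $d$. No conjugate of $\tau$ is purely imaginary, so $\tau^2$
has no negative conjugate.

Now assume that $\tau$ has no negative conjugate. If $d=1$, the map
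$(x,y) \mapsto (y,x+y^{\tau})$ has dynamical degree $\tau$. If $\tau$ is a quadratic
unit, then its norm is $1$, and Theorem \ref{thm:main0} applies. In the remaining
cases, let $\beta_1,\dots,\beta_{d-1}$ be the other conjugates, and let
$\varrho<1$ be the largest of their moduli. Then
\begin{equation} \label{eqn:norm}
\tau\varrho>1,
\end{equation}
because $\tau\varrho^{d-1}$ is at least the modulus of the norm of $\tau$, which is
at least $1$, and at least $2$ when $d=2$.

Let $l$ be the number of the $\beta_j$ of modulus $\varrho$, and put
$v_q:=\sum_{|\beta_j|=\varrho}(\beta_j/\varrho)^q$. This is a real number with
$|v_q| \le l$. If $\beta_j$ is not real, then $\beta_j/|\beta_j|$ is not a root of
unity, as its square is $\beta_j/\bar{\beta}_j$. If $\beta_j$ is real, it is
positive. By Vinogradov's theorem, the average of $v_q$ over the primes $q \le x$
therefore tends to $0$ or $1$, and the average of $v_q^2=v_q\bar{v}_q$ tends to $l$.
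Since
\[
\max(v_q,0)=\frac{v_q+|v_q|}{2} \ge \frac{1}{2}\Bigl(v_q+\frac{v_q^2}{l}\Bigr),
\]
the average of $\max(v_q,0)$ has lower limit at least $1/2$. Hence the primes $q$
with $v_q \ge 1/4$ have lower density at least $1/(4l)$ in the primes, and form a
large set. As $q \to \infty$ in this set, the coefficients of the minimal polynomial
$t^d+b_1t^{d-1}+\cdots+b_d$ of $\tau^q$ satisfy
\[
-b_1=(1+o(1))\,\tau^q, \qquad b_2=(v_q+o(1))\,(\tau\varrho)^q, \qquad
b_j=O\bigl((\tau\varrho^2)^q\bigr) \quad (j \ge 3).
\]
In view of (\ref{eqn:norm}) and $\varrho<1$, condition (\ref{eqn:pisot}) holds, for
any fixed $K$, for all but finitely many $q$ in the set. Thus for each prime
$m \ge d+2$, Proposition \ref{pro:pisot} realizes $\tau^{mq}$ over every prime field
for a large set of primes $q$. As $Y$ is birational to $\PP^2$ over $k$, the theorem
follows from Lemma \ref{lem:sieve}.
\end{proof}

\begin{remark} \label{rem:sharp}
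For every $L$ there is a Salem number $\tau$ such that none of
$\tau,\tau^2,\dots,\tau^L$ is the dynamical degree of a birational self-map of a
projective surface, over any field. Indeed, every Pisot number other than a
reciprocal quadratic one is the limit of a strictly decreasing sequence $(\tau_i)$
of Salem numbers \cite{S}, while the set of all dynamical degrees of such maps is
well ordered \cite{BC}. For each $n \le L$, only finitely many of the numbers
$\tau_i^n$ can therefore be dynamical degrees. The degrees of the $\tau_i$ tend to
infinity, so this argument does not decide whether $\Lambda$ contains all but
finitely many Salem numbers of each fixed degree. We leave that question open.
A positive answer would give $n \log \tau \in \EE$ for all large $n$.
\end{remark}

\end{document}
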